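\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\tM}{\widetilde M}
\newcommand{\bL}{\overline\Lambda}
\newcommand{\eps}{\varepsilon}

\title{Conformal dimension and von Neumann algebras of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the II$_1$ factor of an ICC hyperbolic Coxeter group remembers the conformal dimension of the Gromov boundary, as soon as this dimension is greater than $2$. The same holds among cubulated hyperbolic groups whose boundaries have the combinatorial Loewner property. This gives an invariant of stable isomorphism that takes a dense set of values in $[2,\infty)$ on Bourdon's lattices in Fuchsian buildings. In particular, the graph products of $\mathbb Z/q\mathbb Z$ over a pentagon, $q\geq 3$, have pairwise non-isomorphic von Neumann algebras.
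\end{abstract}

\maketitle

\section{Introduction}

The conformal dimension $\Cdim(\Gamma)$ of a non-elementary hyperbolic group $\Gamma$ is the infimum of the Hausdorff dimensions of the Ahlfors regular metrics on $\partial\Gamma$ that are quasisymmetric to a visual metric. This quasi-isometry invariant originates in work of Pansu \cite{Pa89}, and the version used here is that of Bourdon and Pajot \cite{BP03}. It often separates groups with homeomorphic boundaries. A well-known family of examples is given by the graph products
\[
\Gamma_{m,q}=\langle s_i,\ i\in\mathbb Z/m\mathbb Z\mid s_i^q,\ [s_i,s_{i+1}]\rangle,\qquad m\geq5,\ q\geq3.
\]
These are ICC lattices in right-angled Fuchsian buildings, and Bourdon \cite{Bo97} showed that
\begin{equation}\label{eq:bourdon}
\Cdim(\Gamma_{m,q})=1+\frac{\log(q-1)}{\arccosh\big((m-2)/2\big)}.
\end{equation}

We are interested in whether this number can be read off from the group von Neumann algebra $L\Gamma$. The general structure theorems for factors of hyperbolic groups, such as solidity \cite{Oz04} and strong solidity \cite{CS13}, hold for all of them and so do not tell them apart. Cowling and Haagerup \cite{CH89} distinguished lattices in the groups $Sp(n,1)$ by their weak amenability constants, and lattices with property (T) are now known to be far more rigid \cite{OA26a}. Neither result applies to cubulated groups, by which we mean groups acting properly and cocompactly on a CAT(0) cube complex. These have the Haagerup property, and their weak amenability constant is $1$ \cite{GH10}.

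Among cubulated groups there is in fact a good deal of collapse. All interpolated free group factors are isomorphic \cite{OA26b}, so by \cite{Dy93} the factor of a free product of $m\geq 3$ copies of $\mathbb Z/q\mathbb Z$ depends on neither $m$ nor $q$. In the other direction, Shlyakhtenko \cite{Sh26} proved that vanishing of the first $\ell^2$-Betti number is a stable $W^*$-invariant of finitely presented sofic groups, which divides the groups $\Gamma_{m,q}$ into two classes. The rigidity theorems for graph products in \cite{DV25,HI25} concern diffuse vertex algebras.

Our main result recovers the conformal dimension for two large classes of cubulated groups. The combinatorial Loewner property of Bourdon and Kleiner \cite{BK13} is recalled in Section~\ref{sec:flows}. Every boundary that is quasisymmetric to an Ahlfors regular Loewner space has this property.

\begin{thm}\label{thm:main}
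Let $\Gamma$ and $\Lambda$ be ICC hyperbolic groups, each of which is either a Coxeter group, or a cubulated group whose boundary has the combinatorial Loewner property. If $L\Gamma$ and $L\Lambda$ are stably isomorphic, then
\[
\max\{2,\Cdim(\Gamma)\}=\max\{2,\Cdim(\Lambda)\}.
\]
\end{thm}

Thus the behavior of free products changes completely once neighboring generators are made to commute.

\begin{cor}\label{cor:buildings}
The stable isomorphism class of $L\Gamma_{m,q}$ determines $\max\{2,\Cdim(\Gamma_{m,q})\}$, and these numbers are dense in $[2,\infty)$. The factors $L\Gamma_{5,q}$, $q\geq3$, are pairwise not stably isomorphic.
\end{cor}

We do not settle the question for arbitrary hyperbolic groups, since the proof needs walls in one group and a Loewner type subgroup in the other. These two requirements are independent, and Theorem~\ref{thm:main} comes from the following inequality.

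\begin{thm}\label{thm:inequality}
Let $\Gamma$ and $\Lambda$ be hyperbolic groups with $\Lambda$ cubulated, and suppose that $L\Gamma$ is isomorphic to a corner of $\mathbb M_n(L\Lambda)$. If $\Sigma<\Gamma$ is a hyperbolic subgroup whose boundary has the combinatorial Loewner property, and if $\Cdim(\Sigma)>2$, then $\Cdim(\Sigma)\leq\Cdim(\Lambda)$.
\end{thm}

To describe the proof, suppose that $\max\{2,\Cdim(\Lambda)\}<p<\Cdim(\Sigma)$. As in \cite{IPR24}, where proper proximality is shown to be a $W^*$-invariant, we use the commuting conjugation actions of the two groups on $\mathcal B(\ell^2\Lambda)$. The Besov functions of \cite{BP03} give many diagonal operators whose commutators with $\mathbb C\Lambda$ lie in the Schatten class $S_p$ (compare \cite{EN18}). On the other hand, a suitable random walk on $\Sigma$ contracts $S_p$-valued cocycles. The difficulty is that the unitaries of $\Sigma$ are only $\|\cdot\|_2$-limits of elements of $\mathbb C\Lambda$, at an unknown rate, so that their commutators need not lie in any Schatten class.

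We overcome this with a deformation built from the walls of $\Lambda$, of the kind used in Popa's deformation/rigidity theory \cite{Po07} by Peterson and Sinclair \cite{PS12,Si11}. In Section~\ref{sec:walls} we show that, after averaging by the random walk, $\Sigma$ is displaced by only $O(\sqrt t)$ at time $t$. This is the rate that an element of $\mathbb C\Lambda$ would have. In Section~\ref{sec:commutators} we convert such a rate into a Schatten norm estimate. It follows in Section~\ref{sec:proofs} that the averaged boundary functions commute with $\Sigma$, which contradicts non-amenability by an argument going back to Ozawa \cite{Oz04}.

\section{Preliminaries and notation}

We write $\lambda$ for the left regular representation of any group. If $\theta$ is a finitely supported function and $\pi$ is a representation, then $\pi(\theta)=\sum_g\theta(g)\pi(g)$. Note that $|\theta|\leq\theta'$ implies $\|\lambda(\theta)\|\leq\|\lambda(\theta')\|$. In a tracial von Neumann algebra, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace norms, while Schatten norms are written $\|\cdot\|_{S_p}$. Limits over an index $i$ are taken along a fixed free ultrafilter. The letters $C$ and $c$ denote positive constants that may change from line to line.

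\subsection{Hyperbolic groups}

We use the following properties of a hyperbolic group $G$, with Gromov compactification $\overline G$.

\begin{enumerate}[(H1)]
\item The action on $\overline G$ is amenable \cite[Section 5.3]{BO08}. That is, for $F\subset G$ finite and $\eps>0$ there is a norm continuous map $\beta:\overline G\to{\rm Prob}(G)$ with $\|\beta(ax)-a\beta(x)\|_1\leq\eps$ for $a\in F$, $x\in\overline G$. In particular $C(\overline G)\rtimes G$ is nuclear.
\item The left and right regular representations give a min-continuous map from $C^*_\lambda(G)\odot C^*_\rho(G)$ to the Calkin algebra (see \cite{Oz04}). Hence, if $\Ad$ is the conjugation representation and $(\zeta_i)$ is bounded and weakly null in $\ell^2G$, then
\[
\lim_i\|\Ad(\theta)\zeta_i\|\leq\|\lambda(\theta)\|\lim_i\|\zeta_i\|.
\]
\item There is $d$ such that $\|\lambda(\theta)\|\leq Ck^d\|\theta\|_2$ whenever $\theta$ is supported in the ball of radius $k\geq1$ \cite{dlH88}.
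\item $G$ is weakly amenable \cite{Oz08}.
\end{enumerate}

The next lemma is a standard consequence of (H4).

\begin{lem}\label{lem:extend}
Suppose that a normal representation of $LG$ commutes with a representation of a $C^*$-algebra $B$. If their product is min-contractive on $\mathbb CG\odot B$, then it is min-contractive on $LG\odot B$.
\end{lem}
\begin{proof}
Take finitely supported multipliers $m_k$ with $\|m_k\|_{\rm cb}\leq C$ that converge to the identity in the point-ultraweak topology. For $z\in LG\odot B$, the images of $(m_k\otimes{\rm id})(z)$ have norm at most $C\|z\|_{\min}$ and converge weakly to the image of $z$. A min-bounded $*$-homomorphism is min-contractive.
\end{proof}

\subsection{Majorization}

We need a tracial form of Herz's majorization principle.

\begin{lem}\label{lem:herz}
Let $(N,\tau)$ be a tracial von Neumann algebra, let $e,e'\in N$ be projections, and let $u:G\to\mathcal U(eNe)$ and $u':G\to\mathcal U(e'Ne')$ be homomorphisms.
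\begin{enumerate}[$($i$)$]
\item For $y\in eNe'$ we have
\[
\Big\|\sum_g\theta(g)u_gyu_g'^*\Big\|_2^2\leq\big\|\Ad u(|\theta|)\,|y^*|\big\|_2\,\big\|\Ad u'(|\theta|)\,|y|\big\|_2 .
\]
\item If $u$ takes values in a von Neumann subalgebra $M$, and $y\in eNe$ is positive, then
\[
\|\Ad u(|\theta|)\,y\|_2\leq\|\Ad u(|\theta|)\,E_M(y^2)^{1/2}\|_2 .
\]
\end{enumerate}
\end{lem}
\begin{proof}
The polar decomposition of $y$ and the Cauchy--Schwarz inequality give
\[
|\tau(y^*u_gyu_g'^*)|\leq\tau(u_g|y^*|u_g^*|y^*|)^{1/2}\,\tau(u_g'|y|u_g'^*|y|)^{1/2}.
\]
Expanding the square and applying Cauchy--Schwarz to the double sum proves (i). For (ii), expand the square and apply the Lieb--Uhlmann inequality \cite{Uh77},
\[
\tau(x_1^{1/2}x_2^{1/2})\leq\tau\big(E_M(x_1)^{1/2}E_M(x_2)^{1/2}\big)\qquad(x_1,x_2\geq0),
\]
to $x_1=u_gy^2u_g^*$ and $x_2=u_hy^2u_h^*$.
\end{proof}

\section{Groups with small flows}\label{sec:flows}

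Let $\Sigma$ be a group with a finite symmetric generating set $S$, and let $2\leq p<\infty$. For $\theta\in\mathbb R\Sigma$ we set
\[
N_p(\theta)=\inf\sum_j\|\lambda(\theta_j)\|^{2/p}\|\theta_j\|_1^{1-2/p},
\]
where the infimum is over finite families of non-negative $\theta_j\in\mathbb R\Sigma$ with $|\theta|\leq\sum_j\theta_j$. This is a submultiplicative norm, and $\|\lambda(|\theta|)\|\leq N_p(\theta)$. If $u$ is contained in a multiple of the regular representation, then
\begin{equation}\label{eq:Np}
\Big\|\sum_g\theta(g)u_gXu_g^*\Big\|_{S_p}\leq N_p(\theta)\|X\|_{S_p}.
\end{equation}
Indeed, write $\theta=\sum_j\theta_j'$ with $|\theta_j'|\leq\theta_j$. The $j$th piece has norm at most $\|\theta_j\|_1$ on the bounded operators, and at most $\|\lambda(\theta_j)\|$ on $S_2$ by Fell's absorption principle. Now interpolate.

\begin{defn}
A flow for a finitely supported probability measure $\mu$ on $\Sigma$ is a matrix $\Theta=(\theta_{s,r})_{s,r\in S}$ over $\mathbb R\Sigma$ such that
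\begin{equation}\label{eq:flow}
(s-1)\mu=\sum_{r\in S}\theta_{s,r}(r-1)\qquad(s\in S).
\end{equation}
Its size is $|\Theta|_p=\max_s\sum_rN_p(\theta_{s,r})$. We say that $\Sigma$ has small $p$-flows if, for some $S$, some $\mu$ has a flow with $|\Theta|_p<1$.
\end{defn}

Geometrically, the $s$th row of $\Theta$ transports $\mu$ to $s\mu$ along the edges of the Cayley graph. Such transport patterns are used in \cite{Go15} to study $\ell^p$-cohomology. Every $\mu$ has a flow, since the elements $r-1$ generate the augmentation ideal as a left ideal. If $\Theta$ is a flow for $\mu$, then $\Theta^n$ is a flow for $\mu^n$, and $|\Theta^n|_p\leq|\Theta|_p^n$.

\subsection{The combinatorial Loewner property}

For the rest of this section $\Sigma$ is non-elementary hyperbolic, and $Z=\partial\Sigma$ carries a visual metric $\varrho$, scaled so that $\diam Z>2$. Let $\nu$ be a Patterson--Sullivan probability measure \cite{Co93}. It is Ahlfors regular of some dimension $D>0$, and $s_*\nu\leq C\nu$ for $s\in S$.

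For $k\geq0$ choose a maximal $2^{-k}$-separated set $Z_k\subset Z$ and a Borel nearest point map $\pi_k:Z\to Z_k$. Given $f:Z_k\to[0,\infty)$ and a curve $\gamma$, let $\ell_f(\gamma)$ be the sum of $f(z)$ over those $z\in Z_k$ for which the open ball $B(z,2^{-k})$ meets $\gamma$. For a family $\mathcal F$ of curves, $\Mod_{Q,k}(\mathcal F)$ is the infimum of $\|f\|_Q^Q$ over all $f$ with $\ell_f\geq1$ on $\mathcal F$. It is monotone and subadditive in $\mathcal F$.

Following \cite{BK13}, $Z$ has the combinatorial Loewner property with exponent $Q>1$ if it is arcwise connected and the following hold for all $k$.
\begin{enumerate}[(L1)]
\item If $A_1,A_2$ are disjoint continua of diameter at least $2^{-k}$, and ${\rm dist}(A_1,A_2)\leq\Delta\min_j\diam A_j$, then the curves joining them have $\Mod_{Q,k}\geq\phi(\Delta)>0$.
\item If $r\geq2^{-k}$, then the curves joining $\overline B(x,r)$ to $Z\setminus B(x,Lr)$ have $\Mod_{Q,k}\leq\psi(L)$, where $\psi(L)\to0$ as $L\to\infty$.
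\end{enumerate}
In this case $Q=\Cdim(\Sigma)$ \cite{BK13,Ca13}. We now assume that this property holds, and fix $2\leq p<Q$.

\begin{lem}\label{lem:curve}
For each $\kappa\in(0,1)$ there are $L\geq1$, $n_0\in\mathbb N$ and a sequence $a_n\to0$ with the following property. Let $r=2^{-j}$, let $k\geq j+n_0$, and let $A_1,A_2\subset B(x,r/\kappa)$ be continua of diameter at least $\kappa r$. For every $f:Z_k\to[0,\infty)$ there is a curve $\gamma\subset B(x,Lr)$ joining $A_1$ to $A_2$, with $\diam\gamma\geq\kappa r/4$ and
\[
\ell_f(\gamma)\leq a_{k-j}\|f\|_{\ell^p(B(x,2Lr))}.
\]
\end{lem}
\begin{proof}
Choose points of $A_1$ and $A_2$ at distance at least $\kappa r/2$. Passing to subcontinua near these points, we may assume that $A_1,A_2$ have diameter at least $\kappa r/8$ and are at distance at least $\kappa r/4$. By (L1) and (L2), for suitable $L$ and $n_0$ the family $\mathcal F$ of curves joining them inside $B(x,Lr)$ has modulus at least some $c_0=c_0(\kappa)>0$. By (L2), the curves of $\mathcal F$ that meet a given ball $B(z,2^{-k})$ have modulus at most $\psi_{k-j}$, where $0<\psi_n\to0$.

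We may assume that $f$ is supported in $B(x,2Lr)$ and that $\|f\|_p=1$. Set $h=\min\{1,(2\psi_{k-j}/c_0)^{1/p}\}$. There are at most $h^{-p}$ points with $f(z)>h$, and none if $h=1$. So the curves of $\mathcal F$ that avoid the corresponding balls have modulus at least $c_0/2$. One of them therefore satisfies
\[
\ell_f(\gamma)\leq C\|f1_{\{f\leq h\}}\|_Q\leq Ch^{1-p/Q}.\qedhere
\]
\end{proof}

Given $R\geq2$ and $F:Z_k\to\mathbb R$, we write $\hat F=F\circ\pi_k$ and
\[
\nabla F(z)=\max\{|F(z)-F(z')|:z'\in Z_k,\ \varrho(z,z')\leq R2^{-k}\}.
\]
The balls that meet a curve $\gamma$ form a connected cover of it, so the oscillation of $\hat F$ on $\gamma$ is at most $\ell_{\nabla F}(\gamma)$. The next proof combines the chaining argument of Heinonen and Koskela \cite{HK98} with a renormalization of the type used by Kigami \cite{Ki23}.

\begin{prop}\label{prop:poincare}
There are $R,C,c>0$ such that for all $k$ and all $F:Z_k\to\mathbb R$,
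\[
\iint|\hat F(x)-\hat F(y)|\,d\nu(x)\,d\nu(y)\leq C2^{-ck}\|\nabla F\|_p.
\]
\end{prop}
\begin{proof}
Every closed ball $\overline B(x,2^{-j})$, $j\geq0$, contains a continuum of diameter at least $2^{-j}$. We apply Lemma~\ref{lem:curve} with $f=\nabla F$, taking both $A_1$ and $A_2$ to be this continuum. For $j\leq k-n_0$ this gives a curve $\gamma_j(x)\subset B(x,L2^{-j})$ of diameter at least $c2^{-j}$. A second application, with a smaller $\kappa$, joins $\gamma_j(x)$ to $\gamma_{j+1}(x)$.

The constants so far do not depend on $R$. We may therefore fix $R$ so large that $|\hat F(x)-\hat F(x')|\leq\nabla F(\pi_kx)$ for $x'\in\gamma_{k-n_0}(x)$. If $x,y$ lie in a ball $B$ of radius $(R+1)2^{-j}$ and $k-j$ is large, then a third application joins $\gamma_j(x)$ to $\gamma_j(y)$. After enlarging $L$ and $(a_n)$, we obtain $|\hat F(x)-\hat F(y)|\leq H(x)+H(y)$, where
\[
H(x)=\sum_{l=j}^ka_{k-l}\|\nabla F\|_{\ell^p(B(x,L2^{-l}))}.
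\]
By Fubini's theorem and Ahlfors regularity, the average over $x\in B$ of the $p$th power of the $l$th norm is at most $C2^{-(l-j)D}\|\nabla F\|^p_{\ell^p(L'B)}$, for a fixed dilate $L'B$. Hence
\begin{equation}\label{eq:local}
\avg_{x,y\in B}|\hat F(x)-\hat F(y)|\leq\delta_{k-j}\|\nabla F\|_{\ell^p(L'B)},
\end{equation}
where $\delta_n=C\sum_{l=0}^na_{n-l}2^{-lD/p}\to0$.

For $j=k-n$ define $PF:Z_j\to\mathbb R$ by letting $PF(z)$ be the average of $\hat F$ over $B(z,2^{-j})$. The balls $L'B(z,(R+1)2^{-j})$, $z\in Z_j$, have bounded overlap. So \eqref{eq:local} and H\"older's inequality give
\[
\|\nabla PF\|_p\leq C\delta_n\|\nabla F\|_p,\qquad\|\widehat{PF}-\hat F\|_{L^1(\nu)}\leq C\delta_n2^{-jD/p}\|\nabla F\|_p.
\]
Fix $n$ with $C\delta_n\leq1/2$, and apply $P$ repeatedly until a level below $n$ is reached. At such a level the oscillation of any function is at most $C$ times the norm of its gradient, since $Z$ is connected. The left side in the statement is therefore at most
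\[
C\sum_{0\leq l\leq k/n}2^{-l}2^{-(k-ln)D/p}\|\nabla F\|_p\leq C2^{-ck}\|\nabla F\|_p.\qedhere
\]
\end{proof}

\subsection{Constructing flows}

\begin{thm}\label{thm:flows}
If $\partial\Sigma$ has the combinatorial Loewner property and $2\leq p<\Cdim(\Sigma)$, then $\Sigma$ has small $p$-flows.
\end{thm}
\begin{proof}
Let $\eps_0$ be the parameter of the visual metric. For $z\in Z_k$ let $g_z\in\Sigma$ be the point at distance $\lfloor k\log2/\eps_0\rfloor$ on a geodesic ray from $1$ to $z$. The following hold uniformly in $k$, by hyperbolicity:
\begin{itemize}
\item the map $z\mapsto g_z$ has bounded multiplicity;
\item $d(g_z,g_{z'})\leq C$ if $\varrho(z,z')\leq R2^{-k}$;
\item $d(sg_{\pi_kx},g_{\pi_k(sx)})\leq C$ for $s\in S$ and $x\in Z$.
\end{itemize}
Let $\mu$ be the image of $\nu$ under $x\mapsto g_{\pi_kx}$.

For $G:\Sigma\to\mathbb R$ set $F(z)=G(g_z)$, and let $dG$ be the vector $(G(hr)-G(h))_{|h|\leq Ck,\,r\in S}$. Then $\|\nabla F\|_p\leq C\|dG\|_p$, and
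\[
|(s\mu-\mu)(G)|\leq\int|G(sg_{\pi_kx})-G(g_{\pi_k(sx)})|\,d\nu(x)+\Big|\int\hat F\,d(s_*\nu-\nu)\Big|.
\]
The fibers of $\pi_k$ have measure at most $C2^{-kD}$, so the first term is at most $C2^{-kD/p}\|dG\|_p$ by H\"older's inequality. The second is at most $C2^{-ck}\|dG\|_p$, by Proposition~\ref{prop:poincare} and the bound $s_*\nu\leq C\nu$. The Hahn--Banach theorem now gives $\theta_{s,r}$, supported in the ball of radius $Ck$, that satisfy \eqref{eq:flow} and $\|\theta_{s,r}\|_{p'}\leq C2^{-ck}$. Here $p'$ is the conjugate exponent.

Split $|\theta_{s,r}|$ into $O(k)$ pieces whose non-zero values agree up to a factor of $2$, and a remainder of $\ell^1$-norm at most $\|\theta_{s,r}\|_\infty$. Each of the pieces $\theta$ satisfies $\|\theta\|_2^{2/p}\|\theta\|_1^{1-2/p}\leq2\|\theta\|_{p'}$. By (H3) we get $|\Theta|_p\leq Ck^{d+1}2^{-ck}$, which is less than $1$ for large $k$.
\end{proof}

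\section{Averaging the wall deformation}\label{sec:walls}

In this section and the next we work in the following setting.
\begin{itemize}
\item $\Lambda$ is a non-elementary cubulated hyperbolic group, and $M=L\Lambda$, with canonical unitaries $(v_a)_{a\in\Lambda}$.
\item $\Gamma$ is a hyperbolic group, and $L\Gamma=eMe$ for a non-zero projection $e\in M$. Its canonical unitaries are $(u_g)_{g\in\Gamma}$, with $u_1=e$.
\item $\Sigma=\langle S\rangle$ is a non-amenable subgroup of $\Gamma$ with small $p$-flows, where $p\geq2$.
\end{itemize}
We write $\Ad(g)y=u_gyu_g^*$. By uniqueness of the standard form, $\Ad$ on $L^2(eMe)$ is the conjugation representation on $\ell^2\Gamma$, so (H2) applies to it.

\subsection{The deformation}

Fix a vertex $o$ of the cube complex. Let $\mathcal W$ be the set of hyperplanes, and let $d(ao,bo)$ be the number of them that separate $ao$ from $bo$. The orbit map is a quasi-isometry for this metric.

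For $0<t\leq1$, equip $\Omega=\{\pm1\}^{\mathcal W}$ with the product measure under which each coordinate has mean $\exp(-t)$. Each coordinate then equals $-1$ with probability at most $t/2$. Set $\tM_t=L^\infty(\Omega)\rtimes\Lambda$. Let $\chi_a\in L^\infty(\Omega)$ be the product of the coordinates indexed by the hyperplanes separating $o$ from $ao$. Then $\chi$ is a cocycle, and
\[
\langle\chi_a,\chi_b\rangle=\exp(-t\,d(ao,bo)).
\]
The formula $\alpha(Fv_a)=F\chi_av_a$, for $F\in L^\infty(\Omega)$, defines a trace-preserving automorphism $\alpha=\alpha_t$ of $\tM_t$. We have $\alpha^2={\rm id}$, and $\|\alpha_t(x)-x\|_2\to0$ as $t\to0$ for each $x\in M$.

The conjugation action of $\Sigma$ on $L^2(e\tM_te)$ need not be tempered. The next lemma shows that it is asymptotically tempered on bounded elements whose $\|\cdot\|_2$-norm is much larger than $\sqrt t$.

\begin{lem}\label{lem:tempered}
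Suppose that $t_i\to0$, that $y_i\in e\tM_{t_i}e$ are uniformly bounded, and that $\eps_i\geq\|y_i\|_2$ satisfy $\eps_i^2/t_i\to\infty$. Let $b\in L^2(eMe)$ be the weak limit of $E_M(y_i)/\eps_i$. Then for $\theta\in\mathbb R\Sigma$,
\[
\lim_i\|\Ad(\theta)(y_i/\eps_i-b)\|_2\leq\|\lambda(|\theta|)\|.
\]
\end{lem}
\begin{proof}
We have $\lim_i\|y_i/\eps_i-b\|_2\leq1$. The component of this sequence in $L^2(M)$ is weakly null, and is covered by (H2). It remains to consider $\zeta=((y_i-E_M(y_i))/\eps_i)_i$, as a vector in the Hilbert space ultraproduct of the spaces $L^2(\tM_{t_i})\ominus L^2(M)$, and to show that
\begin{equation}\label{eq:goal}
\|\Ad(\theta)\zeta\|\leq\|\lambda(|\theta|)\|\,\|\zeta\|.
\end{equation}
Let $\mathcal H$ be the closed span of $M\zeta M$. The left and right actions of $M$ on $\mathcal H$ need not be normal.

\emph{Step 1: the representation of $\mathbb C\Lambda\odot M^{\rm op}$ on $\mathcal H$ is min-contractive.}
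Let $\mathcal I$ be the set of non-empty finite subsets of $\mathcal W$. Products of centered and normalized coordinates give an identification
\[
L^2(\tM_t)\ominus L^2(M)=\ell^2\mathcal I\otimes\ell^2\Lambda.
\]
Here $\Lambda$ acts on the left by $\pi\otimes\lambda$, where $\pi$ is the permutation representation, and $M$ acts on the right on the second factor only. For $E\subset\mathcal W$ finite, let $\Pi_E$ be the projection onto the span of the sets that meet $E$.

An element $y=\sum_ay_av_a$ of $\tM_t$ is an $\ell^2\Lambda$-valued function on $\Omega$, bounded by $\|y\|$. Setting the coordinates in $E$ equal to $1$ gives a function in the kernel of $\Pi_E$, which differs from $y$ on a set of measure at most $|E|t/2$. Hence $\|\Pi_Ey\|_2^2\leq2|E|t\|y\|^2$. Since $\eps_i^2/t_i\to\infty$, it follows that $\Pi_E$ vanishes on $\mathcal H$.

Fix $F\subset\Lambda$ finite and $\eps>0$, and take $\beta$ as in (H1). For each hyperplane $\mathfrak h$ choose $a_{\mathfrak h}\in\Lambda$ with $a_{\mathfrak h}o$ at uniformly bounded distance from $\mathfrak h$. Carriers of hyperplanes are convex, and only finitely many meet a given ball. Thus, for fixed $a$, the Gromov product of $aa_{\mathfrak h}$ and $a_{a\mathfrak h}$ tends to infinity as $\mathfrak h\to\infty$. By uniform continuity of $\beta$ there is a finite $E$ such that
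\[
\|\beta(a_{a\mathfrak h})-a\beta(a_{\mathfrak h})\|_1\leq2\eps\qquad(a\in F,\ \mathfrak h\notin E).
\]
For $I\in\mathcal I$ let $\beta_I$ be the average of $\beta(a_{\mathfrak h})$ over $\mathfrak h\in I$. Define an isometry $V:\ell^2\mathcal I\to\ell^2\mathcal I\otimes\ell^2\Lambda$ by $V\delta_I=\delta_I\otimes\beta_I^{1/2}$. Then
\[
\|(V\pi(a)-(\pi\otimes\lambda)(a)V)(1-\Pi_E)\|\leq\sqrt{2\eps}\qquad(a\in F).
\]
The isometry $V\otimes1$ is right $M$-modular. By Fell's absorption principle its target, with left action $\pi\otimes\lambda\otimes\lambda$, is a multiple of the coarse bimodule. So $z=\sum_{a\in F}v_a\otimes x_a^{\rm op}$ acts on $\mathcal H$ with norm at most $\|z\|_{\min}+\sqrt{2\eps}\sum_a\|x_a\|$. As $\eps$ is arbitrary, Step 1 follows.

\emph{Step 2: the normal parts.}
Let $P_l$ and $P_r$ be the projections onto the largest subspaces of $\mathcal H$ on which the left and right actions, respectively, are normal. They commute with each other and with both actions. By Step 1 and Lemma~\ref{lem:extend}, $M\odot M^{\rm op}$ acts min-contractively on $P_l\mathcal H$. Applying this to the sequence $(y_i^*)$ gives the same for $P_r\mathcal H$. On $(P_l\vee P_r)\mathcal H$ we therefore have
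\[
\|\Ad(\theta)\|\leq\Big\|\sum_g\theta(g)u_g\otimes(u_g^*)^{\rm op}\Big\|_{\min}=\|\lambda(\theta)\|.
\]

\emph{Step 3: the singular part.}
Represent $\zeta'=(1-P_l)(1-P_r)\zeta$ by a sequence $c_i\in e\tM_{t_i}e$, and set $b_i=E_M(c_ic_i^*)^{1/2}$ and $b_i'=E_M(c_i^*c_i)^{1/2}$. Both have the same $\|\cdot\|_2$-norm as $c_i$. If $b_\infty$ is the weak limit of $b_i$, then for $x\in M_+$,
\[
\langle xb_\infty,b_\infty\rangle\leq\lim_i\tau(xb_i^2)=\langle x\zeta',\zeta'\rangle.
\]
The functional on the left is normal and the one on the right is singular, so $b_\infty=0$. In the same way $b_i'\to0$ weakly. Both parts of Lemma~\ref{lem:herz}, followed by (H2), give
\[
\|\Ad(\theta)\zeta'\|^2\leq\lim_i\|\Ad(|\theta|)b_i\|_2\|\Ad(|\theta|)b_i'\|_2\leq\|\lambda(|\theta|)\|^2\|\zeta'\|^2.
\]
Together with Step 2 this proves \eqref{eq:goal}.
\end{proof}

\subsection{A contraction estimate}

Let $L_0\subset L^2(eMe)$ be the orthogonal complement of the $\Ad(\Sigma)$-invariant vectors, and let $\upsilon$ be the uniform measure on $S\cup\{1\}$. A sequence of almost invariant unit vectors in $L_0$ would be weakly null. Then (H2) would give $\|\lambda(\upsilon)\|=1$, contradicting Kesten's criterion. So there is $C_0$ such that
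\begin{equation}\label{eq:gap}
\|x\|_2\leq C_0\max_{s\in S}\|\Ad(s)x-x\|_2\qquad(x\in L_0),
\end{equation}
and consequently $\|\Ad(\upsilon)|_{L_0}\|<1$.

Start with a measure that has a flow of size less than $1$, and take a convex combination with $\upsilon$, giving $\upsilon$ a small positive weight. The new measure still has a flow of size less than $1$, and it acts on $L_0$ with norm less than $1$. Passing to a convolution power, we fix from now on a measure $\mu$ and a flow $\Theta=(\theta_{s,r})$ with
\begin{equation}\label{eq:mu}
|\Theta|_p\leq1/8,\qquad2C_0\|\Ad(\mu)|_{L_0}\|\leq1/8.
\end{equation}

Define a unitary representation $\sigma=\sigma_t$ of $\Sigma$ on $eL^2(\tM_t)\alpha(e)$ by
\[
\sigma(g)y=u_g\,y\,\alpha(u_g^*).
\]
Set $\xi=e\alpha(e)$ and $\dis(y)=\max_{s\in S}\|\sigma(s)y-y\|_2$. Let $\mathcal C_t$ be the convex hull of $\sigma(\Sigma)\xi=\{u_g\alpha(u_g^*):g\in\Sigma\}$. Every $\eta\in\mathcal C_t$ satisfies $\|\eta\|\leq1$ and $\alpha(\eta)=\eta^*$.

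\begin{prop}\label{prop:contract}
There are $\delta,C>0$ such that, if $t<\delta$ and $\eta\in\mathcal C_t$ satisfies $\|\eta-e\|_2<\delta$, then
\[
\dis(\sigma(\mu)\eta)\leq\tfrac12\dis(\eta)+C\sqrt t.
\]
\end{prop}
\begin{proof}
Otherwise there are $t_i\to0$ and $\eta_i\in\mathcal C_{t_i}$ with $\|\eta_i-e\|_2\to0$ such that, setting $\eps_i=\dis(\eta_i)$,
\[
\dis(\sigma(\mu)\eta_i)>\eps_i/2+i\sqrt{t_i}.
\]
We have $\eps_i\to0$. By \eqref{eq:flow} the left side is at most $C\eps_i$, so $\eps_i^2/t_i\to\infty$. We now suppress the index $i$. For $r\in S$ set $y_r=\sigma(r)\eta-\eta$, so that $\|y_r\|\leq2$ and $\|y_r\|_2\leq\eps$. Let $b_r$ be the weak limit of $E_M(y_r)/\eps$. Since $\|y_r-y_re\|_1\leq\eps\|\alpha(e)-e\|_2=o(\eps)$, we have $b_r\in L^2(eMe)$.

We first claim that for $\theta\in\mathbb R\Sigma$,
\begin{equation}\label{eq:claim}
\lim_i\|\sigma(\theta)y_r/\eps-\Ad(\theta)b_r\|_2\leq2\|\lambda(|\theta|)\|.
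\end{equation}
Choose $A=A_i\to\infty$ so slowly that $A\|\alpha(u_g)-u_g\|_2\to0$ for $g$ in the support of $\theta$. Write $y_r=y'+y''$, where $y'=y_r1_{[0,A\eps]}(|y_r|)$. Both terms lie in $e\tM\alpha(e)$, and
\[
\|y'\|\leq\min\{2,A\eps\},\qquad\|y''\|_1\leq\eps/A.
\]
The first bound gives $\|\sigma(\theta)y'-\Ad(\theta)(y'e)\|_2=o(\eps)$. The second shows that $E_M(y'e)/\eps\to b_r$ weakly. By Lemma~\ref{lem:tempered},
\[
\lim_i\|\sigma(\theta)y'/\eps-\Ad(\theta)b_r\|_2\leq\|\lambda(|\theta|)\|.
\]
For the other term, Lemma~\ref{lem:herz}(i) and $\alpha^2={\rm id}$ give
\[
\|\sigma(\theta)y''\|_2^2\leq\big\|\Ad(|\theta|)\,|y''^*|\big\|_2\,\big\|\Ad(|\theta|)\,\alpha(|y''|)\big\|_2.
\]
The elements $|y''^*|$ and $\alpha(|y''|)$ lie in $e\tM e$. They have operator norm at most $2$, $\|\cdot\|_2$-norm at most $\eps$, and $\|\cdot\|_1$-norm $o(\eps)$. So Lemma~\ref{lem:tempered} applies to each of them with $b=0$. Hence $\lim_i\|\sigma(\theta)y''\|_2/\eps\leq\|\lambda(|\theta|)\|$, which proves \eqref{eq:claim}.

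Next we show that $(b_r)_{r\in S}$ is a coboundary. Since $\alpha(y_r)=y_r^*$, for $x\in M$ we have
\[
\tau(xy_r^*)=\tau(\alpha(x)y_r)=\tau(xy_r)+o(\eps).
\]
Thus $b_r=b_r^*$. Set $m=E_M(\eta\eta^*)\in eMe$. As $(\sigma(r)\eta)(\sigma(r)\eta)^*=\Ad(r)(\eta\eta^*)$, we have $\|\Ad(r)m-m\|_2\leq2\eps$ and
\[
\Ad(r)m-m=E_M(y_r\eta^*+\eta y_r^*+y_ry_r^*).
\]
Up to an error that is $o(\eps)$ in $\|\cdot\|_1$, the right side is $E_M(y_re+ey_r^*)$. After division by $\eps$ it therefore converges weakly to $2b_r$. By \eqref{eq:gap}, the projection of $m/\eps$ onto $L_0$ has norm at most $2C_0$. Its weak limit $m_\infty\in L_0$ satisfies $2b_r=\Ad(r-1)m_\infty$. Using \eqref{eq:flow} and \eqref{eq:mu},
\[
\Big\|\sum_r\Ad(\theta_{s,r})b_r\Big\|_2=\tfrac12\|\Ad((s-1)\mu)m_\infty\|_2\leq1/8.
\]
Finally, $\sigma((s-1)\mu)\eta=\sum_r\sigma(\theta_{s,r})y_r$. So \eqref{eq:claim} gives
\[
\lim_i\dis(\sigma(\mu)\eta)/\eps\leq2|\Theta|_p+1/8<1/2,
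\]
which is a contradiction.
\end{proof}

\begin{cor}\label{cor:energy}
Set $\eta_n=\sigma_t(\mu^n)\xi$. For all small $t$ and all $n\leq2t^{-1/4}$,
\[
\dis(\eta_n)\leq C(2^{-n}+\sqrt t).
\]
Moreover, $\max_{n\leq2t^{-1/4}}\|\eta_n-e\|_2\to0$ as $t\to0$.
\end{cor}
\begin{proof}
We have $\|\eta_{n+1}-\eta_n\|_2\leq C\dis(\eta_n)$. As long as $\eta_0,\dots,\eta_{n-1}$ are within $\delta$ of $e$, Proposition~\ref{prop:contract} therefore gives $\dis(\eta_n)\leq2^{-n}\dis(\xi)+C\sqrt t$ and
\[
\|\eta_n-e\|_2\leq\|\xi-e\|_2+C\dis(\xi)+Cn\sqrt t.
\]
The right side tends to $0$ with $t$, uniformly for $n\leq2t^{-1/4}$. Both statements follow by induction.
\end{proof}

\section{Commutators with boundary functions}\label{sec:commutators}

We let $M$ act by left multiplication on $H=L^2(M)=\ell^2\Lambda$. For $f\in\ell^\infty\Lambda$ define $T_f\in\mathcal B(H)$ by $T_f\delta_a=f(a^{-1})\delta_a$, and write $P_A=T_{1_A}$. For $y\in\tM_t$ define $K_y\in\mathcal B(H)$ by
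\[
K_y\hat x=\widehat{E_M(y\alpha(x))}\qquad(x\in M).
\]
Then $\|K_y\|\leq\|y\|$, and
\begin{equation}\label{eq:Kmod}
K_{xy\alpha(x')}=xK_yx'\qquad(x,x'\in M).
\end{equation}
If $y=\sum_cv_cy_c$ with $y_c\in L^2(\Omega)$, then the matrix entries of $K_y$ are
\begin{equation}\label{eq:entries}
\langle K_y\delta_b,\delta_a\rangle=\langle y_{ab^{-1}},\chi_b\rangle.
\end{equation}
In particular they are bounded by $\|y\|_2$. The operator $w=K_1$ is diagonal, with entries $\exp(-t\,d(o,ao))$.

\begin{prop}\label{prop:hardy}
Suppose that $p\geq2$ and $p>\Cdim(\Lambda)$. There is a dense set of functions $f\in C(\bL)$ for each of which there is a constant $C_f$ such that
\[
\|[K_y,T_f]\|_{S_p}\leq C_f\big(\|y\|_2^2/t\big)^{1/p}\,\|y\|^{1-2/p}\qquad(0<t\leq1,\ y\in\tM_t).
\]
\end{prop}
\begin{proof}
Choose a geodesic spanning tree of a Cayley graph of $\Lambda$, rooted at $1$, and let $a_j$ be the ancestor of $a$ at level $j\leq|a|$. Let $\delta_0$ be such that geodesic triangles are $\delta_0$-thin, so that $d(a_j,b_j)\leq\delta_0$ whenever $j\leq(a|b)$. For $|z|=j$ set
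\[
U_z=\{a:|a|\geq j,\ d(a_j,z)\leq\delta_0\}.
\]
Let $\mathcal D$ be the set of $f\in C(\bL)$ for which $\sum_{|z|=j}\osc(f,U_z)^p$ decays exponentially in $j$.

We first check that $\mathcal D$ is dense, following \cite{BP03}. Take an Ahlfors $Q'$-regular metric $\varrho'$ on $\partial\Lambda$ that is quasisymmetric to a visual metric, with $Q'<p$. For $a\in\Lambda$ let $x_a\in\partial\Lambda$ be the endpoint of a ray from $1$ that passes at uniformly bounded distance from $a$. For $|z|=j$, the points $x_a$ with $a\in U_z$ lie in a visual ball $V_z$ about $x_z$ of radius $C\exp(-\eps_0j)$, where $\eps_0$ is the visual parameter. For fixed $j$ these balls have bounded overlap.

Let $r_z$ be the $\varrho'$-diameter of $V_z$. By quasisymmetry, $V_z$ contains a $\varrho'$-ball of radius $r_z/C$. Since $\partial\Lambda$ is uniformly perfect, the quasisymmetry is H\"older, so $r_z\leq C2^{-cj}$. Ahlfors regularity gives $\sum_{|z|=j}r_z^{Q'}\leq C$, and hence $\sum_{|z|=j}r_z^p$ decays exponentially. Thus every $\varrho'$-Lipschitz function on $\partial\Lambda$, extended by $f(a)=f(x_a)$, belongs to $\mathcal D$. The linear space $\mathcal D$ also contains the finitely supported functions, so it is dense.

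Next we decompose $\Lambda\times\Lambda$. Let $j(a,b)$ be the largest $j\leq\min\{|a|,|b|\}$ such that $d(a_l,b_l)\leq\delta_0$ for all $l\leq j$. This differs from $(a|b)$ by a bounded amount, so every geodesic from $a$ to $b$ passes at bounded distance from $a_{j(a,b)}$.

Partition $\{a:|a|\geq j\}$ into the singletons at level $j$ and the subtrees rooted at level $j+1$. The set $\{(a,b):j(a,b)=j\}$ is a disjoint union of rectangles $A\times A'$ whose sides are cells of this partition. Call this family of rectangles $\mathcal R_j$. If $A\times A'\in\mathcal R_j$ and $z$ is the level $j$ ancestor of $A$, then $A\cup A'\subset U_z$. Each cell, and each $z$, occurs in a bounded number of these rectangles. So $\mathcal R_j$ splits into boundedly many families in which the sets $A$ are pairwise disjoint and the sets $A'$ are pairwise disjoint. For any $Y\in\mathcal B(H)$ it follows that
\begin{equation}\label{eq:blocks}
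\|Y\|_{S_p}\leq C\sum_j\Big(\sum_{A\times A'\in\mathcal R_j}\|P_AYP_{A'}\|_{S_p}^p\Big)^{1/p}.
\end{equation}

Fix $A\times A'\in\mathcal R_j$, with ancestor $z$, and fix $c\in\Lambda$. Let $J_c$ be the set of $b$ such that $b^{-1}\in A'$ and $(cb)^{-1}\in A$. For $b\in J_c$, a geodesic from $b^{-1}c^{-1}$ to $b^{-1}$ passes near $z$. Translating by $b$, we see that $bz$ lies in a bounded neighborhood of a fixed geodesic from $c^{-1}$ to $1$. Since $d(b,b')\geq d(bz,b'z)-2j$, for $b\in J_c$ we get
\[
\sum_{b'\in J_c}\langle\chi_b,\chi_{b'}\rangle=\sum_{b'\in J_c}\exp(-t\,d(bo,b'o))\leq C(j+1/t)\leq C(j+1)/t.
\]
This bounds the norm of the Gram matrix of $(\chi_b)_{b\in J_c}$. By \eqref{eq:entries},
\[
\|P_AK_yP_{A'}\|_{S_2}^2=\sum_c\sum_{b\in J_c}|\langle y_c,\chi_b\rangle|^2\leq C(j+1)\|y\|_2^2/t.
\]
Subtracting a constant from $f$, and using $\|X\|_{S_p}^p\leq\|X\|_{S_2}^2\|X\|^{p-2}$, we obtain
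\[
\|P_A[K_y,T_f]P_{A'}\|_{S_p}^p\leq C\osc(f,U_z)^p\,(j+1)\,\big(\|y\|_2^2/t\big)\,\|y\|^{p-2}.
\]
For $f\in\mathcal D$ the result now follows from \eqref{eq:blocks}.
\end{proof}

\section{Invariance of conformal dimension}\label{sec:proofs}

\begin{thm}\label{thm:general}
Let $\Gamma$ and $\Lambda$ be hyperbolic groups with $\Lambda$ cubulated, and suppose that $L\Gamma\cong e(L\Lambda)e$. If a non-amenable subgroup $\Sigma<\Gamma$ has small $p$-flows, where $p\geq2$, then $p\leq\Cdim(\Lambda)$.
\end{thm}
\begin{proof}
The algebra $L\Lambda$ is non-amenable, so $\Lambda$ is non-elementary and we are in the setting of Section~\ref{sec:walls}. Suppose that $p>\Cdim(\Lambda)$. For $\nu\in\mathbb R\Sigma$ and $Y\in\mathcal B(H)$ write
\[
\nu\cdot Y=\sum_g\nu(g)u_gYu_g^*\in\mathcal B(eH).
\]
Let $n_t=\lfloor t^{-1/4}\rfloor$. Let $\Phi:\mathcal B(H)\to\mathcal B(eH)$ be a point-ultraweak limit, along a subnet of $t\to0$, of the maps
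\[
Y\mapsto\frac1{n_t}\sum_{n_t\leq n<2n_t}\mu^n\cdot Y.
\]
Then $\Phi$ is unital and completely positive, it is bimodular over the right multiplication operators, and $\mu\cdot\Phi(Y)=\Phi(Y)$ for all $Y$.

\emph{Step 1: if $T=T_f$ with $f$ as in Proposition~\ref{prop:hardy}, then $(s-1)\cdot\Phi(T)\in S_p$ for $s\in S$.}
By \eqref{eq:Kmod} we have $\nu\cdot w=K_{\sigma(\nu)\xi}$. Define
\[
X(\nu)=\nu\cdot(wT)-(\nu\cdot w)Te.
\]
A direct computation shows that for $g\in\Sigma$,
\begin{equation}\label{eq:twisted}
X(g)=u_gw[T,u_g^*]e,\qquad X(g\nu)=g\cdot X(\nu)+u_g(\nu\cdot w)[T,u_g^*]e.
\end{equation}
For $y\in\tM_t$ and $x\in M$ we have $K_y[T,x]=[K_y,T]x-[K_{y\alpha(x)},T]$. So if $\|y\|\leq2$ and $\|x\|\leq1$, Proposition~\ref{prop:hardy} gives
\begin{equation}\label{eq:hardy2}
\|K_y[T,x]\|_{S_p}\leq C\big(\|y\|_2^2/t\big)^{1/p}.
\end{equation}

Set $\nu_{n,s}=(s-1)\mu^n$ and $x_n=\max_s\|X(\nu_{n,s})\|_{S_p}$. By \eqref{eq:twisted} and \eqref{eq:hardy2}, $x_0\leq Ct^{-1/p}$. By \eqref{eq:flow} we have $\nu_{n+1,s}=\sum_r\theta_{s,r}\nu_{n,r}$. Also, $\sigma(\nu_{n,r})\xi=\sigma(r)\eta_n-\eta_n$ has operator norm at most $2$ and $\|\cdot\|_2$-norm at most $\dis(\eta_n)$. The representation of $\Sigma$ on $eH$ extends normally to $L\Sigma$, so \eqref{eq:Np} applies to it. Combining \eqref{eq:Np}, \eqref{eq:twisted} and \eqref{eq:hardy2} yields
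\[
x_{n+1}\leq\tfrac18x_n+C\big(\dis(\eta_n)^2/t\big)^{1/p}.
\]
By Corollary~\ref{cor:energy}, for $n\leq2n_t$ the last term is at most $C(1+2^{-2n/p}t^{-1/p})$. Hence $x_n\leq C(1+2^{-2n/p}t^{-1/p})$. In particular $x_n\leq C$ for $n_t\leq n<2n_t$, with $C$ independent of $t$.

We have
\[
\nu_{n,s}\cdot T=X(\nu_{n,s})+(\nu_{n,s}\cdot w)Te+(s-1)\cdot\big(\mu^n\cdot((1-w)T)\big).
\]
We claim that the last two terms tend weakly to $0$ as $t\to0$, uniformly for $n_t\leq n<2n_t$. The operator $\nu_{n,s}\cdot w$ has norm at most $2$, and its matrix entries are at most $\dis(\eta_n)\to0$. This takes care of the second term.

For the third, $\mu^n\cdot w=K_{\eta_n}$ differs from $K_e=ew$ by a bounded operator whose entries are at most $\|\eta_n-e\|_2\to0$. Since $w\to1$ strongly, $\mu^n\cdot(1-w)\to0$ weakly. As $0\leq w\leq1$, the Cauchy--Schwarz inequality gives, for $\zeta\in eH$,
\[
|\langle(\mu^n\cdot((1-w)T))\zeta,\zeta\rangle|^2\leq\|T\|^2\|\zeta\|^2\langle(\mu^n\cdot(1-w))\zeta,\zeta\rangle\to0.
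\]
This proves the claim. Thus $(s-1)\cdot\Phi(T)$ is a weak limit of a bounded net in $S_p$, and so lies in $S_p$.

\emph{Step 2: $\Phi(T_f)$ commutes with $L\Sigma$ for all $f\in C(\bL)$.}
By density we may take $T=T_f$ as in Step 1. Set $Y_s=(s-1)\cdot\Phi(T)$. Since $\mu\cdot\Phi(T)=\Phi(T)$, equation \eqref{eq:flow} gives $Y_s=\sum_r\theta_{s,r}\cdot Y_r$. By \eqref{eq:Np},
\[
\max_s\|Y_s\|_{S_p}\leq\tfrac18\max_s\|Y_s\|_{S_p}.
\]
These norms are finite, so $Y_s=0$ for all $s\in S$.

\emph{Step 3: the contradiction.}
Let $\rho$ be the right regular representation of $\Lambda$ on $H$. The operators $T_f$, $f\in C(\bL)$, and $\rho_a$, $a\in\Lambda$, form a covariant representation. By (H1) they generate a nuclear $C^*$-algebra $B$. Since $\Phi(T_f\rho_a)=\Phi(T_f)\rho_a$, Step 2 shows that $\Phi(B)$ commutes with $L\Sigma$. So $x\otimes b\mapsto x\Phi(b)$ is unital and completely positive on $L\Sigma\otimes_{\max}B=L\Sigma\otimes_{\min}B$.

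In particular, the representation of $L\Sigma\odot\rho(\mathbb C\Lambda)$ on $eH$ is min-contractive. By Lemma~\ref{lem:extend}, so is that of $L\Sigma\odot M^{\rm op}$. The element $\sum_{s\in S}u_s\otimes(u_s^*)^{\rm op}$ has min-norm $\|\sum_{s\in S}\lambda(s)\|$, and it maps $\hat e$ to $|S|\hat e$. By Kesten's criterion $\Sigma$ is amenable, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
If $F$ is a finite group with an irreducible representation of dimension at least $n$, then $\mathbb M_n(L\Lambda)$ is a corner of $L(\Lambda\times F)$. The group $\Lambda\times F$ is again hyperbolic and cubulated, and it has the same boundary as $\Lambda$. So we may assume that $L\Gamma$ is a corner of $L\Lambda$. The group $\Sigma$ is non-elementary, hence non-amenable. By Theorems~\ref{thm:flows} and~\ref{thm:general}, every $p$ with $2\leq p<\Cdim(\Sigma)$ satisfies $p\leq\Cdim(\Lambda)$.
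\end{proof}

For Coxeter groups we use the following theorem of Bourdon and Kleiner \cite{BK13}. Let $W$ be a hyperbolic Coxeter group with connected boundary and $\Cdim(W)>1$. If every proper connected parabolic limit set has conformal dimension strictly smaller than $\Cdim(W)$, then $\partial W$ has the combinatorial Loewner property.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Hyperbolic Coxeter groups are cubulated \cite{NR03}. By symmetry, it is enough to assume that $Q=\Cdim(\Gamma)>2$ and to show that $Q\leq\Cdim(\Lambda)$. If $\partial\Gamma$ has the combinatorial Loewner property, this is Theorem~\ref{thm:inequality} with $\Sigma=\Gamma$.

Suppose that $\Gamma$ is a Coxeter group. Its special subgroups are quasiconvex, hence hyperbolic. Let $\Sigma$ be a special subgroup that is minimal subject to $\Cdim(\Sigma)\geq Q$. If $\partial\Sigma$ were disconnected, then $\Sigma$ would be an amalgam of two proper special subgroups over a finite group \cite[Chapter 8]{Da08}. For a hyperbolic group of conformal dimension greater than $1$ that splits over a finite group, the conformal dimension is the maximum of those of the infinite vertex groups \cite{CM22}. This would contradict minimality, so $\partial\Sigma$ is connected.

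Proper parabolic subgroups of $\Sigma$ are conjugate to proper special subgroups, so by minimality their limit sets have conformal dimension less than $Q$. The theorem of Bourdon and Kleiner shows that $\partial\Sigma$ has the combinatorial Loewner property. Theorem~\ref{thm:inequality} then gives $Q\leq\Cdim(\Sigma)\leq\Cdim(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:buildings}]
The Davis realization of the building of $\Gamma_{m,q}$ is a CAT(0) cube complex, on which the group acts properly and cocompactly \cite{Da08}. The boundary is quasisymmetric to an Ahlfors regular Loewner space \cite{BP99}, so it has the combinatorial Loewner property \cite{BK13}. Hence Theorem~\ref{thm:main} applies.

For fixed $m$, the numbers \eqref{eq:bourdon} increase strictly to infinity with $q$. Their consecutive gaps are at most $\log(3/2)/\arccosh((m-2)/2)$, and the first of them tends to $1$ as $m\to\infty$. This gives density. For $m=5$ we have $\arccosh(3/2)=\log\frac{3+\sqrt5}2$, so $\Cdim(\Gamma_{5,q})>2$ exactly when $q\geq4$. The numbers $\max\{2,\Cdim(\Gamma_{5,q})\}$, $q\geq3$, are therefore distinct.
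\end{proof}

\section{Open problems}

We close with three questions that the method above does not reach.

\begin{problem}
Does Theorem~\ref{thm:inequality} hold when $\Lambda$ is not cubulated? The case of property (T) would need a new idea, since there is then no deformation to play the role of $\alpha_t$.
\end{problem}

\begin{problem}
Does Theorem~\ref{thm:main} hold when stable isomorphism is weakened to von Neumann equivalence in the sense of \cite{IPR24}? Step 3 in the proof of Lemma~\ref{lem:tempered} relies on the identification of $L^2(eMe)$ with $\ell^2\Gamma$, which is not available for a general coupling.
\end{problem}

\begin{problem}
When $\Cdim(\Gamma_{m,q})>2$, does $L\Gamma_{m,q}$ determine both $m$ and $q$?
\end{problem}

\begin{thebibliography}{OA26b}

\bibitem[Bo97]{Bo97} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997).

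\bibitem[BK13]{BK13} M. Bourdon and B. Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. 7 (2013).

\bibitem[BP99]{BP99} M. Bourdon and H. Pajot, \emph{Poincar\'e inequalities and quasiconformal structure on the boundary of some hyperbolic buildings}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem[BP03]{BP03} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[Ca13]{Ca13} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem[CM22]{CM22} M. Carrasco and J. Mackay, \emph{Conformal dimension of hyperbolic groups that split over elementary subgroups}, Invent. Math. 227 (2022).

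\bibitem[CS13]{CS13} I. Chifan and T. Sinclair, \emph{On the structural theory of II$_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem[Co93]{Co93} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem[CH89]{CH89} M. Cowling and U. Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. 96 (1989).

\bibitem[Da08]{Da08} M. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem[DV25]{DV25} D. Drimbe and S. Vaes, \emph{$W^*$-correlations of II$_1$ factors and rigidity of tensor products and graph products}, arXiv:2507.04691.

\bibitem[Dy93]{Dy93} K. Dykema, \emph{Free products of hyperfinite von Neumann algebras and free dimension}, Duke Math. J. 69 (1993).

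\bibitem[EN18]{EN18} H. Emerson and B. Nica, \emph{K-homological finiteness and hyperbolic groups}, J. Reine Angew. Math. 745 (2018).

\bibitem[Go15]{Go15} A. Gournay, \emph{Boundary values, random walks, and $\ell^p$-cohomology in degree one}, Groups Geom. Dyn. 9 (2015).

\bibitem[GH10]{GH10} E. Guentner and N. Higson, \emph{Weak amenability of CAT(0)-cubical groups}, Geom. Dedicata 148 (2010).

\bibitem[dlH88]{dlH88} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).

\bibitem[HK98]{HK98} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998).

\bibitem[HI25]{HI25} C. Horbez and A. Ioana, \emph{Rigidity for graph product von Neumann algebras}, preprint, 2025.

\bibitem[IPR24]{IPR24} I. Ishan, J. Peterson and L. Ruth, \emph{Von Neumann equivalence and properly proximal groups}, Adv. Math. 438 (2024).

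\bibitem[Ki23]{Ki23} J. Kigami, \emph{Conductive homogeneity of compact metric spaces and construction of $p$-energy}, Mem. Eur. Math. Soc. 5 (2023).

\bibitem[NR03]{NR03} G. Niblo and L. Reeves, \emph{Coxeter groups act on CAT(0) cube complexes}, J. Group Theory 6 (2003).

\bibitem[OA26a]{OA26a} OpenAI, \emph{Arithmeticity of twisted finite correspondences for lattices over local fields}, preprint, 2026.

\bibitem[OA26b]{OA26b} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026.

\bibitem[Oz04]{Oz04} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004).

\bibitem[Oz08]{Oz08} N. Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

\bibitem[Pa89]{Pa89} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. 14 (1989).

\bibitem[PS12]{PS12} J. Peterson and T. Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems 32 (2012).

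\bibitem[Po07]{Po07} S. Popa, \emph{Deformation and rigidity for group actions and von Neumann algebras}, Proc. ICM 2006, Vol. I, Eur. Math. Soc., 2007.

\bibitem[Sh26]{Sh26} D. Shlyakhtenko, \emph{Vanishing of the first $L^2$-Betti number and $W^*$-equivalence}, arXiv:2612.45955.

\bibitem[Si11]{Si11} T. Sinclair, \emph{Strong solidity of group factors from lattices in $SO(n,1)$ and $SU(n,1)$}, J. Funct. Anal. 260 (2011).

\bibitem[Uh77]{Uh77} A. Uhlmann, \emph{Relative entropy and the Wigner--Yanase--Dyson--Lieb concavity in an interpolation theory}, Comm. Math. Phys. 54 (1977).

\end{thebibliography}

\end{document}
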